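\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Negative $K$-theory of analytic functions]{Negative $K$-theory of algebras of bounded analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{19D35, 46J15, 30H05, 13E15, 46L80}
\keywords{negative $K$-theory, Hardy algebra, disc algebra, coherent ring, homotopy invariance, Hilbert modular cusp.}

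\begin{abstract}
It is proved that $K_{-2}$ of the Hardy algebra $H^\infty$ and of the disc algebra has infinite rank. Hence the polynomial ring over the coherent ring $H^\infty$ is not coherent, and $K_{-2}$ is not homotopy invariant on uniform algebras. A singly generated uniform algebra has trivial $K_{-2}$ if and only if it is a $C^*$-algebra.
\end{abstract}
\maketitle

\section*{Introduction}

McVoy and Rubel \cite{McRu} proved that the algebra $H^\infty$ of bounded analytic functions on the unit disc is a coherent ring. Its finitely presented modules even have free resolutions of length at most two, so that homologically it resembles a regular noetherian ring of dimension two. Coherence need not pass to polynomial rings, by an example of Soublin \cite{Soub}, and one may ask whether it does so for $H^\infty$. If it did in any number of variables, all negative $K$-groups of $H^\infty$ would vanish. We answer both questions in the negative (Theorems \ref{main} and \ref{coh}):

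{\em The group $K_{-2}(H^\infty)$ contains a free abelian group of rank continuum, and the ring $H^\infty[t]$ is not coherent.}

Schlichting \cite{Schl} conjectured that the negative $K$-groups of an abelian category vanish. He proved this for $K_{-1}$, and in all negative degrees for noetherian categories; see \cite{AGH} for stably coherent categories and $t$-structures. Neeman \cite{Neem} disproved the conjecture with a category of acyclic complexes. Our theorem shows that it fails for the finitely presented modules over $H^\infty$.

The same classes bear on homotopy invariance. Rosenberg \cite{Rose} conjectured that negative algebraic $K$-theory is homotopy invariant on $C^*$-algebras, and Corti\~nas and Thom \cite{CoTh} proved this in the commutative case. Aoki \cite{Aoki} proved that $K_{-1}$ is homotopy invariant on all Banach rings. He also showed that the continuity property behind his proof fails in lower degrees. We show that the conclusion itself fails in degree $-2$ for the disc algebra, although this algebra is homotopy equivalent to $\C$ (Theorem \ref{htpy}). Among singly generated uniform algebras, the vanishing of $K_{-2}$ characterizes the self-adjoint ones (Theorem \ref{single}). Our classes have no analogue in the self-adjoint setting, and we do not decide Rosenberg's conjecture for $K_{-2}$ of noncommutative $C^*$-algebras.

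The classes come from a surface singularity whose resolution contains a cycle of rational curves. That such a cycle contributes to $K_{-2}$ is a theorem of Weibel \cite{Weib}. We map the disc to the surface so that a radius tends to the singular point while going around the cycle infinitely often. Any relation in $K$-theory involves only finitely many functions, and we show that this would force the winding to be bounded. The final contradiction is in the spirit of Dowker's observation \cite{Dowk} that the exponential map $\R\to\R/\Z$ is essential on the \v Cech--Stone compactification.

In Section 1 we recall the link between $K_{-2}$ and cdh cohomology, and prove that a cdh class has bounded winding along bounded holomorphic curves.

Section 2 constructs the winding disc from Hirzebruch's resolution of a Hilbert modular cusp.

In Section 3 the resulting class is shown to have infinite order. The main point is to control functions which have no limit at the boundary.

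Section 4 contains the theorems stated above.

The following conventions are used throughout:

1) $K_n$ denotes nonconnective algebraic $K$-theory of the underlying ring;

2) schemes are separated and of finite type over $\C$, and $X(\C)$ is the associated reduced complex space;

3) $H^i_{\cdh}(X)$ denotes cdh cohomology with coefficients in $\Z$;

4) $\D$ is the open unit disc, and $H^\infty(\Omega)$ is the algebra of bounded holomorphic functions on $\Omega$, so that $H^\infty=H^\infty(\D)$;

5) $A(\D)$ is the disc algebra, and $A^\infty(\Omega)$ consists of the holomorphic functions all of whose derivatives extend continuously to $\overline\Omega$;

6) if $u$ is a continuous map to $\R/\Z$ and $\delta$ is a path in its domain, then $\Delta(u,\delta)\in\R$ is the increment of a continuous real lift of $u\circ\delta$.

\section{Cdh classes and holomorphic curves}

We use four standard facts.

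(a) There is a homomorphism
$$
r:K_{-2}(X)\longrightarrow H^2_{\cdh}(X),
$$
natural in the scheme $X$, which is bijective if $X$ has dimension two. Indeed, every scheme is cdh-locally smooth. So the cdh sheaves associated with $K_q$ vanish for $q<0$, and the one associated with $K_0$ is $\Z$. The map $r$ is obtained by sheafifying the $K$-theory spectrum and passing to its lowest homotopy sheaf. Bijectivity is the case $d=2$ of the isomorphism $K_{-d}(X)\cong H^d_{\cdh}(X)$ for $d$-dimensional schemes; see \cite{CHSW} and \cite{Haes}.

(b) Let $Y\to X$ be proper and an isomorphism outside a closed subscheme $Z\subset X$, and let $E$ be the preimage of $Z$. There is an exact sequence
$$
\cdots\to H^i_{\cdh}(Y)\oplus H^i_{\cdh}(Z)\to H^i_{\cdh}(E)\xrightarrow{\partial}H^{i+1}_{\cdh}(X)\to\cdots,
$$
compatible with base change on $X$. Nilpotents do not affect these groups \cite[Lecture 12]{MVW}.

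(c) If $Y$ is smooth, then $H^1_{\cdh}(Y)=0$ \cite[Lecture 13]{MVW}.

(d) Singular cohomology of complex points satisfies cdh descent. Hence there are natural maps $H^i_{\cdh}(X)\to H^i(X(\C),\Z)$, compatible with the sequences in (b).

Recall also that $H^1(X(\C),\Z)$ is the group of homotopy classes of continuous maps $X(\C)\to\R/\Z$. A map represents zero exactly when it has a continuous real lift.

\begin{defn}
A continuous map $u:X(\C)\to\R/\Z$ is called a \emph{cdh map} if its class lies in the image of $H^1_{\cdh}(X)$.
\end{defn}

\begin{lem}\label{curve}
Let $C$ be a reduced curve whose normalization is a disjoint union of projective lines. Then every continuous map $C(\C)\to\R/\Z$ is a cdh map.
\end{lem}

\begin{proof}
Apply (b) and (d) to the normalization, with $Z$ the singular set. In both theories $H^1$ vanishes on the normalization and on $Z$, and the groups $H^0$ agree. So $H^1_{\cdh}(C)\to H^1(C(\C),\Z)$ is bijective.
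\end{proof}

A continuous path can run around a cycle of curves any number of times. The next result says that this cannot happen inside a holomorphic curve.

\begin{prop}\label{bounded}
Let $Z$ be a scheme, $u:Z(\C)\to\R/\Z$ a cdh map, and $L\subset Z(\C)$ a compact set. There is a constant $c$ with the following property. If $\Omega$ is a connected Riemann surface and $g:\Omega\to Z(\C)$ is holomorphic with image in $L$, then
$$
|\Delta(u\circ g,\delta)|\le c
$$
for every path $\delta$ in $\Omega$.
\end{prop}

\begin{proof}
We use induction on $\dim Z$, the case of dimension zero being clear. The preimages under $g$ of the irreducible components of $Z$ are finitely many closed analytic subsets covering $\Omega$, so one of them is $\Omega$. The restriction of a cdh map to a closed subscheme is a cdh map. Hence we may assume that $Z$ is integral.

By resolution of singularities there is a nonzero coherent ideal $\mathcal I$ on $Z$ whose blow-up $p:Z'\to Z$ is smooth. The maps $g$ with image in the zero locus of $\mathcal I$ are covered by the inductive hypothesis. For any other $g$, the ideal generated by $\mathcal I$ on $\Omega$ is nonzero and therefore invertible. By the universal property of blowing up, $g=p\circ g'$ with $g':\Omega\to Z'(\C)$ holomorphic.

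By (c), the map $u\circ p$ has a continuous real lift $h$. Since $p$ is proper, $|h|$ has a finite maximum $m$ on $p^{-1}(L)$. The function $h\circ g'$ lifts $u\circ g$, and so $|\Delta(u\circ g,\delta)|\le 2m$.
\end{proof}

\section{A disc winding around a cusp}

We first recall the resolution of a Hilbert modular cusp from \cite[\S2]{Hirz} and \cite[Chapters I and II]{Geer}.

Fix a real quadratic field, with ring of integers $\mathcal O$ and conjugation $\mu\mapsto\mu'$. Let $\eta>1$ generate the group $V$ of squares of units; then $\eta'=\eta^{-1}$. Write $(\tau_1,\tau_2)$ for a point of the product $\mathbb H^2$ of two upper half-planes, and put $y_j=\operatorname{Im}\tau_j$. The Baily--Borel compactification of $\mathbb H^2/SL_2(\mathcal O)$ is a normal projective surface. Let $o$ be its cusp at infinity, and let
$$
X=\Spec S
$$
be an affine open neighbourhood of $o$ such that $X\setminus\{o\}$ is smooth.

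Put $W_b=\{y_1y_2>b\}\subset\mathbb H^2$. The group $\mathcal O$ acts on $W_b$ by the translations $(\mu,\mu')$, and $\eta$ acts by $(\tau_1,\tau_2)\mapsto(\eta\tau_1,\eta^{-1}\tau_2)$. For large $b$ the sets
$$
N_b=\{o\}\cup W_b/(\mathcal O\rtimes V)
$$
form a fundamental system of open neighbourhoods of $o$, and $N_{2b}$ is relatively compact in $N_b$. Fix such a $b$ with $N_b\subset X(\C)$.

Let $\pi:Y\to X$ be the minimal resolution, $C$ the reduced fibre over $o$, and $U=\pi^{-1}(N_b)$. Then $C$ is a cycle of rational curves, possibly a single nodal one. Moreover $U=\widetilde U/V$, where $V$ acts freely and properly discontinuously, and $\widetilde U$ is the union of $W_b/\mathcal O$ with an infinite chain of projective lines. The chain is covered by charts $(u_k,v_k)$, $k\in\Z$, in which it has the equation $u_kv_k=0$ and in which
\begin{equation}\label{chart}
\begin{aligned}
2\pi i\,\tau_1&=A_{k-1}\log u_k+A_k\log v_k,\\
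2\pi i\,\tau_2&=A'_{k-1}\log u_k+A'_k\log v_k.
\end{aligned}
\end{equation}
Here the $A_k$ are totally positive elements of $\mathcal O$.

Using a partition of unity on $U$, choose a continuous function $\widetilde\theta:\widetilde U\to\R$ with $\widetilde\theta(\eta p)=\widetilde\theta(p)+1$. It induces a continuous map
$$
\theta:U\longrightarrow\R/\Z .
$$

\begin{lem}\label{estimates}
On the preimage of $N_{2b}\setminus\{o\}$ in $\widetilde U$ the following hold.

(i) The function $\widetilde\theta-\dfrac{\log(y_1/y_2)}{2\log\eta}$ is bounded.

(ii) For each $a\in S$ there are $c,\varepsilon>0$ such that
$$
|a-a(o)|\le c\exp\bigl(-\varepsilon\sqrt{y_1y_2}\bigr).
$$
\end{lem}

\begin{proof}
Both assertions are invariant under $V$, and $\pi^{-1}(N_{2b})$ is relatively compact in $U$. It is therefore enough to check them near each point $p$ of the chain.

Take a chart around $p$, and put $s=-\log|u_k|$ and $t=-\log|v_k|$. Near $p$ both $s$ and $t$ are bounded below, and $s+t$ tends to infinity at $p$. The real parts of (\ref{chart}) express $y_1$ and $y_2$ as combinations of $s$ and $t$ with positive coefficients. So, in a small neighbourhood of $p$, each of $y_1,y_2$ lies between two positive multiples of $s+t$. This proves (i).

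The pullback of $a-a(o)$ vanishes on the chain, so it is divisible by $u_kv_k$. Since $|u_kv_k|=e^{-(s+t)}$, this proves (ii).
\end{proof}

Let $P=\{w\in\C:\re w>1/2\}$. For a large constant $\Lambda$ put
\begin{equation}\label{disc}
\tau_1(w)=i\Lambda w^{2/3},\qquad \tau_2(w)=i\Lambda w^{1/3}\qquad(w\in P),
\end{equation}
using principal branches. As $|\arg w|<\pi/2$, we have
\begin{equation}\label{heights}
y_1y_2\ge \frac{\Lambda^2|w|}{4},\qquad \frac12|w|^{1/3}\le\frac{y_1}{y_2}\le|w|^{1/3}.
\end{equation}
Fix $\Lambda$ with $\Lambda^2>16b$. Then (\ref{disc}) defines a holomorphic map
$$
\varphi:P\longrightarrow N_{2b}\setminus\{o\}\subset X(\C),
$$
and $\varphi(w)\to o$ as $|w|\to\infty$. Let $\psi=\pi^{-1}\circ\varphi:P\to U$.

\begin{prop}\label{winding}
(i) There is a constant $c_0$ such that, for every path $\delta$ in $P$ from $w_0$ to $w_1$,
$$
\Bigl|\Delta(\theta\circ\psi,\delta)-\frac{\log|w_1/w_0|}{6\log\eta}\Bigr|\le c_0 .
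$$

(ii) The formula
$$
\Phi(a)(z)=a\Bigl(\varphi\Bigl(\frac{2}{1-z}\Bigr)\Bigr)
$$
defines a homomorphism $\Phi:S\to A^\infty(\D)$.
\end{prop}

\begin{proof}
(i) The map (\ref{disc}) lifts $\psi$ to $\widetilde U$. Its composite with $\widetilde\theta$ is a real lift of $\theta\circ\psi$. By Lemma \ref{estimates}(i) and (\ref{heights}), this lift differs from $\log|w|/(6\log\eta)$ by a bounded function.

(ii) The substitution $w=2/(1-z)$ carries $\overline\D\setminus\{1\}$ onto $\{\re w\ge1\}$. So $\Phi(a)$ is holomorphic near $\overline\D\setminus\{1\}$. By Lemma \ref{estimates}(ii) and (\ref{heights}), the function $a\circ\varphi-a(o)$ decays on $P$ faster than any power of $|w|$. By Cauchy's estimates, so do all its derivatives on $\{\re w\ge1\}$. Since $d/dz=(w^2/2)\,d/dw$, every derivative of $\Phi(a)-a(o)$ tends to zero at $z=1$.
\end{proof}

By Lemma \ref{curve} there is a class $e\in H^1_{\cdh}(C)$ which maps to the class of $\theta|_C$. Fact (b) for $\pi$ gives $\partial e\in H^2_{\cdh}(X)$.

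\begin{defn}
The \emph{cusp class} is the element $x\in K_{-2}(S)$ with $r(x)=\partial e$.
\end{defn}

It exists by (a), since $X$ is a surface.

\section{Nonvanishing of the cusp class}

By a \emph{sector} we mean a set
$$
\Sigma=\{w:\ |w|>\rho,\ \omega_1<\arg w<\omega_2\},\qquad \omega_1<\omega_2,
$$
which is contained in $P$.

\begin{thm}\label{nonzero}
Let $\Omega$ be a connected Riemann surface and $w:\Omega\to P$ a holomorphic function. Let $R$ be a subalgebra of $H^\infty(\Omega)$ containing $a\circ\varphi\circ w$ for all $a\in S$. Assume one of the following:

(i) $\Omega$ is a sector and $w$ is the inclusion;

(ii) there is a path $\gamma:[0,\infty)\to\Omega$ along which $|w|$ tends to infinity and every function of $R$ has a limit.

Then the image of the cusp class in $K_{-2}(R)$ has infinite order.
\end{thm}

\begin{proof}
Suppose that $nx$ maps to zero, where $n\ge1$. As $K$-theory commutes with filtered colimits, $nx$ already vanishes in a finitely generated subalgebra $R_0\subset R$ containing the image of $S$. Put $X_0=\Spec R_0$, and let $f:X_0\to X$ be the induced morphism.

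A finite set of generators embeds $X_0(\C)$ as a closed subset of some $\C^m$. Evaluation gives a holomorphic map
$$
g:\Omega\to X_0(\C),\qquad f\circ g=\varphi\circ w .
$$
The generators are bounded functions, so the closure $L$ of $g(\Omega)$ is a compact subset of $X_0(\C)$.

\emph{Step 1. A relation between circle-valued maps.}
Put $Y_0=X_0\times_XY$, with projections $q:Y_0\to X_0$ and $f':Y_0\to Y$. Let $Z_0=f^{-1}(o)$ and $E_0=q^{-1}(Z_0)$, with their reduced structures. The morphism $q$ is proper and an isomorphism outside $Z_0$. By naturality in (a) and (b),
$$
\partial\bigl(n f'^*e\bigr)=f^*r(nx)=0\quad\text{in }H^2_{\cdh}(X_0).
$$
So $nf'^*e\in H^1_{\cdh}(E_0)$ is the sum of a class coming from $Y_0$ and a class coming from $Z_0$. Represent these by cdh maps
$$
\alpha:Y_0(\C)\to\R/\Z,\qquad \beta:Z_0(\C)\to\R/\Z .
$$
The circle is an absolute neighbourhood retract, so we may extend $\beta$ continuously to a neighbourhood of $Z_0(\C)$ in $X_0(\C)$. The map
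$$
\chi=n\,\theta\circ f'-\alpha-\beta\circ q
$$
is then defined near $E_0(\C)$ in $Y_0(\C)$, and it has a real lift on $E_0(\C)$.

Extend this lift to a continuous real function $h_0$ on $Y_0(\C)$. The circle-valued map $\chi-h_0$ vanishes on $E_0(\C)$, and it has a real lift on the open set where it differs from $1/2$. Hence $\chi$ has a continuous real lift $h$ on an open neighbourhood $N$ of $E_0(\C)$.

\emph{Step 2. The winding must be carried by $\beta$.}
The pair $G=(g,\psi\circ w)$ is a holomorphic map $\Omega\to Y_0(\C)$ with image in the compact set $q^{-1}(L)$. Choose a compact neighbourhood $L'\subset N$ of $q^{-1}(L)\cap E_0(\C)$. Since $\varphi$ tends to $o$ at infinity, every cluster value of $G$ as $|w|\to\infty$ lies in $q^{-1}(L)\cap E_0(\C)$. So there is $\rho_1$ such that $G$ takes values in $L'$ wherever $|w|\ge\rho_1$.

Let $\delta$ be a path in $\Omega$ on which $|w|\ge\rho_1$, and let $w_0,w_1$ be the values of $w$ at its ends. We have
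$$
\Delta(\chi\circ G,\delta)=n\,\Delta(\theta\circ\psi\circ w,\delta)-\Delta(\alpha\circ G,\delta)-\Delta(\beta\circ g,\delta).
$$
The left side is at most $2\max_{L'}|h|$ in absolute value. The term containing $\alpha$ is bounded independently of $\delta$, by Proposition \ref{bounded} applied to $Y_0$. Together with Proposition \ref{winding}(i), this gives a constant $c_1$, independent of $\delta$, such that
\begin{equation}\label{key}
\Bigl|\frac{n\log|w_1/w_0|}{6\log\eta}-\Delta(\beta\circ g,\delta)\Bigr|\le c_1 .
\end{equation}

\emph{Step 3. Case (ii).}
Here $g(\gamma(t))$ converges to a point of $Z_0(\C)$, near which $\beta$ has a bounded real lift. For a large fixed $t_0$, the increments of $\beta\circ g$ along $\gamma|_{[t_0,t]}$ are therefore bounded as $t\to\infty$. Since $|w(\gamma(t))|\to\infty$, this contradicts (\ref{key}).

\emph{Step 4. Case (i).}
Now $g$ need not converge. Nor can Proposition \ref{bounded} be applied to $\beta\circ g$, because $g$ does not take values in $Z_0$. We pass to a limit curve which does.

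Let $\Sigma_0=\{w\neq0:\omega_1<\arg w<\omega_2\}$ be the full angle containing $\Omega$. For $j\ge1$ put $g_j(w)=g(jw)$. These maps are uniformly bounded, and their domains exhaust $\Sigma_0$. By Montel's theorem a subsequence converges locally uniformly to a holomorphic map $g_\infty:\Sigma_0\to\C^m$. As $f(g_j(w))=\varphi(jw)\to o$, the image of $g_\infty$ lies in $L\cap Z_0(\C)$. Proposition \ref{bounded}, applied to $Z_0$, gives a constant $c_2$ with
$$
|\Delta(\beta\circ g_\infty,\delta)|\le c_2
$$
for all paths $\delta$ in $\Sigma_0$.

Fix $w_*\in\Sigma_0$ and $T>1$, and let $\delta_T$ be the segment from $w_*$ to $Tw_*$. For large $j$, inequality (\ref{key}) applies to the segment $j\delta_T$ and gives
$$
\frac{n\log T}{6\log\eta}\le c_1+|\Delta(\beta\circ g_j,\delta_T)| .
$$
Along the subsequence, $\beta\circ g_j$ converges to $\beta\circ g_\infty$ uniformly on $\delta_T$, so the increments converge. We obtain
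$$
n\log T\le 6(c_1+c_2)\log\eta
$$
for every $T>1$, which is absurd.
\end{proof}

\section{The Hardy algebra and the disc algebra}

\begin{thm}\label{main}
Let $R$ be a ring with $A^\infty(\D)\subset R\subset H^\infty$. Then $K_{-2}(R)$ contains a free abelian group of rank continuum. In particular this holds for $H^\infty$, for the disc algebra, and for the algebra of absolutely convergent Taylor series.
\end{thm}

\begin{proof}
For $|\zeta|=1$ put $\Phi_\zeta(a)(z)=\Phi(a)(\bar\zeta z)$, and let $x_\zeta\in K_{-2}(A^\infty(\D))$ be the image of $x$ under $\Phi_\zeta$. It suffices to show that the images of the $x_\zeta$ in $K_{-2}(H^\infty)$ are linearly independent over $\Z$.

Suppose that $\sum_{j=1}^k n_jx_{\zeta_j}=0$ there, with distinct $\zeta_j$. We show that $n_1=0$; after a rotation we may assume $\zeta_1=1$. For $j\ge2$ choose $a_j\in S$ which vanishes at $o$ but not at the point $\varphi(2/(1-\bar\zeta_j))$. The function $\Phi_{\zeta_j}(a_j)$ is bounded away from zero near $z=1$.

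Let $\Sigma=\{|w|>\rho,\ |\arg w|<\pi/4\}$ with $\rho$ large. The substitution $z=1-2/w$ gives a homomorphism $H^\infty\to H^\infty(\Sigma)$ under which all these functions become invertible. For $j\ge2$, the composite of $\Phi_{\zeta_j}$ with this homomorphism therefore factors through $S[1/a_j]$. That ring is regular and noetherian, so its $K_{-2}$ vanishes, and $x_{\zeta_j}$ maps to zero in $K_{-2}(H^\infty(\Sigma))$. For $j=1$ the composite is $a\mapsto a\circ\varphi$. Theorem \ref{nonzero}(i) now gives $n_1=0$.
\end{proof}

\begin{cor}\label{several}
Let $\Omega\subset\C^d$, $d\ge1$, be a bounded domain with Lipschitz boundary, and let $R$ be a ring with $A^\infty(\Omega)\subset R\subset H^\infty(\Omega)$. Then $K_{-2}(R)$ has an element of infinite order.
\end{cor}

\begin{proof}
Let $p\in\partial\Omega$ be a point of maximal norm, and put $\ell(z)=\langle z,p\rangle/|p|^2$. Then $\ell(\Omega)\subset\D$ and $\ell(p)=1$, so $a\mapsto\Phi(a)\circ\ell$ maps $S$ into $A^\infty(\Omega)$.

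The domain contains an open truncated cone with vertex $p$. Choose a direction $v$ in this cone with $\ell(v)\ne0$. Then $p+tv\in\Omega$ for all small complex $t\neq 0$ with $\arg t$ close to zero. Hence
$$
\iota(w)=p-\frac{2v}{\ell(v)w}
$$
maps a truncated angle $\Sigma$ at infinity into $\Omega$. We have $2/(1-\ell(\iota(w)))=w$, so $\Sigma\subset\{\re w>1\}$ and $\Sigma$ is a sector. The composite $S\to R\to H^\infty(\Sigma)$ is $a\mapsto a\circ\varphi$, and Theorem \ref{nonzero}(i) applies.
\end{proof}

\begin{thm}\label{coh}
The finitely presented $H^\infty$-modules form an abelian category with $K_{-2}\ne0$. The polynomial ring $H^\infty[t]$ is not coherent.
\end{thm}

\begin{proof}
Write $R=H^\infty$. We recall why $R$ is coherent \cite{McRu}. The kernel in $H^2(\D,\C^k)$ of a matrix over $R$ is closed and invariant under multiplication by $z$. By the Beurling--Lax--Halmos theorem \cite{Halm} it equals $\Theta H^2(\D,\C^l)$, where $l\le k$ and $\Theta$ is a matrix over $R$ whose boundary values are isometries. A function $\Theta h$ is bounded if and only if $h$ is. So the kernel of the matrix in $R^k$ is $\Theta R^l$, which is free.

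Thus $R$ is coherent, and each finitely presented module has a finite free resolution of length at most two. The finitely presented modules therefore form an abelian category whose bounded derived category consists of the perfect complexes. Its $K$-theory is that of $R$, and the first assertion follows from Theorem \ref{main}.

Suppose that $R[t]$ is coherent. Then so is its localization $B=R[t,t^{-1}]$. The weak dimension of $R$ is at most two, so that of $B$ is at most three \cite[Chapter 1]{Glaz}. Every finitely presented $B$-module then has a finite resolution by finitely generated projective modules. Hence $K_{-1}(B)$ is $K_{-1}$ of a small abelian category, which vanishes by Schlichting's theorem \cite{Schl}. But $K_{-2}(R)$ is a direct summand of $K_{-1}(B)$ by Bass's fundamental theorem. This contradicts Theorem \ref{main}.
\end{proof}

\begin{thm}\label{htpy}
For $A=A(\D)$, the evaluations at $0$ and at $1$ induce different maps
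$$
K_{-2}\bigl(C([0,1],A)\bigr)\longrightarrow K_{-2}(A).
$$
The same holds for $A=A^\infty(\D)$ with $C^\infty([0,1],A)$ in place of $C([0,1],A)$.
\end{thm}

\begin{proof}
Sending $F\in A$ to the path $t\mapsto F(t\,\cdot)$ is a homomorphism into the algebra of continuous paths in the first case, and of smooth paths in the second. Its composite with evaluation at $1$ is the identity of $A$. Its composite with evaluation at $0$ factors through $\C$, and so is zero on $K_{-2}$. Since $K_{-2}(A)\ne0$ by Theorem \ref{main}, the two evaluations differ.
\end{proof}

\begin{thm}\label{single}
Let $A$ be a uniform algebra generated, as a unital Banach algebra, by one element. Then $K_{-2}(A)=0$ if and only if $A$ is self-adjoint. Otherwise $K_{-2}(A)$ has an element of infinite order.
\end{thm}

\begin{proof}
The spectrum $Q\subset\C$ of a generator is compact with connected complement, and $A$ is the closure of the polynomials in $C(Q)$.

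If $Q$ has empty interior, then $A=C(Q)$ by Lavrentiev's theorem. By \cite{CoTh}, the group $K_{-2}(C(Q))$ is the connective $K$-cohomology group $ku^2(Q)$, taken in the \v Cech sense. It vanishes because $Q$ is a decreasing intersection of finite polyhedra, each homotopy equivalent to a graph.

Otherwise let $\Omega$ be a component of the interior of $Q$. The functions of $A$ are holomorphic on $\Omega$, so $A$ is not self-adjoint. Choose a point of $\Omega$ and a point $p\in\partial\Omega$ nearest to it. The segment between them gives a path $\gamma$ in $\Omega$ tending to $p$.

The algebra $A$ is a Dirichlet algebra on $\partial Q$, so every point of $\partial Q$ is a peak point \cite[Chapter II]{Game}. Take $F\in A$ with $F(p)=1$ and $|F|<1$ elsewhere on $Q$. Functions of $A(\D)$ are uniform limits of polynomials, so $a\mapsto\Phi(a)\circ F$ maps $S$ into $A$.

Let $R\subset H^\infty(\Omega)$ be the algebra of restrictions of functions of $A$, and put $w=2/(1-F)$ on $\Omega$. Along $\gamma$ we have $|w|\to\infty$, and every function of $R$ has a limit. By Theorem \ref{nonzero}(ii), the image of $x$ has infinite order in $K_{-2}(R)$, and hence in $K_{-2}(A)$.
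\end{proof}

\begin{rem}
The group $K_{-2}(R)$ is a direct summand of the cokernel of $K_0(R)\to K_0(R[s^{\pm1},t^{\pm1}])$. So for each ring $R$ in Theorem \ref{main} or Corollary \ref{several}, there are finitely generated projective $R[s^{\pm1},t^{\pm1}]$-modules which are not stably extended from $R$.
\end{rem}

\begin{rem}
Along the homotopy of Theorem \ref{htpy}, the cusp class in $K_{-2}(A(\D))$ is zero for every $t<1$ and has infinite order at $t=1$. Indeed, let $a_1,\dots,a_k$ generate the ideal of $o$ in $S$. For $t<1$ the functions $\Phi(a_i)(tz)$ have no common zero in $\overline\D$, so they generate the unit ideal of $A(\D)$. The homomorphism from $S$ then factors through the regular ring $S[b_1,\dots,b_k]/(\sum a_ib_i-1)$.
\end{rem}

\end{document}
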